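\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}
\newcommand{\bits}{\{0,1\}}
\newcommand{\num}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}

\title{On the Complexity of the Nonnegative Rank\\ of Rank-Three Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every nonnegative matrix is a sum of nonnegative matrices of rank one, and the least possible number of terms is its nonnegative rank. Gillis and Glineur proved that a restricted version of this quantity is computable in polynomial time for matrices of rank three and is NP-hard from rank four on. They conjectured that the nonnegative rank itself is NP-hard for fixed rank, possibly already for rank three. We prove this for every fixed rank $r\geq 3$, under randomized reductions with one-sided error. It is even hard to approximate the nonnegative rank within any constant factor when the entries are polynomially bounded integers. Combined with a recent result on decoding linear codes, a second reduction gives a polynomial factor. We also show that, if one-way functions exist, the extension complexity of an $n$-gon cannot be efficiently approximated within $n^{1/2-\delta}$. Finally, every subset of $\bits^p$ is separated from its complement by a polytope of extension complexity $O(2^{p/3})$, which matches the exponent in a lower bound of Hrube\v{s} and Talebanfard.
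\end{abstract}

\section{Introduction}

For $M\in\R^{m\times n}_+$, let $\rank_+(M)$ be the smallest inner dimension $k$ of a factorization $M=UV$ with $U\in\R_+^{m\times k}$ and $V\in\R_+^{k\times n}$. This is the \emph{nonnegative rank} of $M$. When $M$ is the slack matrix of a polytope, it equals the \emph{extension complexity} of that polytope, i.e., the least number of facets of a polytope projecting onto it \cite{Y91}.

Vavasis \cite{Vav} proved that computing $\rank_+(M)$ is NP-hard. Shitov gave a short proof \cite{S17}, and showed that the problem is complete for the existential theory of the reals \cite{S16}. In these reductions the rank of $M$ grows with the input. On the other hand, the inequality $\rank_+(M)\leq k$ can be decided in polynomial time for each fixed $k$ \cite{AGKM,Moi}.\footnote{Best \emph{approximation} in the Frobenius norm is a different problem, which is NP-hard already for inner dimension two; see \cite{Van}.} This leaves the case where $\rank(M)$ is fixed and $k$ is not. The two ranks agree when $\rank(M)\leq2$ \cite{Tho}. For rank three they can be far apart: the largest extension complexity of an $n$-gon lies between $\Omega(\sqrt n)$ \cite{FRT} and $O(n^{2/3})$ \cite{S14}.

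Gillis and Glineur \cite{GG} approached the fixed-rank case through the \emph{restricted nonnegative rank} $\rank_+^*(M)$, for which one also requires $\rank(U)=\rank(M)$. They proved that it is computable in polynomial time when $\rank(M)\leq3$ and NP-hard for each fixed rank $r\geq4$, and they derived from it lower bounds on $\rank_+(M)$. Their hardness theorem does not apply to $\rank_+(M)$, because an optimal $U$ may leave the column space of $M$. They conjectured that $\rank_+$ is also NP-hard for fixed $r\geq4$, and perhaps for $r=3$. We know of no earlier hardness result for $\rank_+$ at any fixed rank. \\

We obtain the following results, in which $n$ is the larger dimension of the matrix.
\begin{enumerate}
\item For every fixed $r\geq3$, approximating the nonnegative rank of a rank-$r$ matrix within any constant factor is NP-hard under randomized reductions, even for integer entries bounded by $n^{18}$ (Theorem~\ref{main}(a)).
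\item For entries written in binary, the factor can be raised to $n^{1/2000}$ (Theorem~\ref{main}(b)). This part relies on a recent inapproximability result for decoding \cite{OAI}.
\item If one-way functions exist, even the factor $n^{1/2-\delta}$ cannot be achieved in polynomial time, for any $\delta>0$. This already holds for slack matrices of polygons (Theorem~\ref{polygon}).
\end{enumerate}
Compared with the hardness theorem of \cite{GG}, the restriction on $U$ is removed, the rank is lowered to its smallest possible value, and exact computation is replaced by approximation. The price is randomness: our reductions exclude polynomial-time algorithms unless $\mathrm{NP}=\mathrm{ZPP}$, and we do not obtain this conclusion from $\mathrm{P}\neq\mathrm{NP}$ alone.

Section~\ref{sdm} encodes a partially defined Boolean function as a matrix of rank at most three. Section~\ref{bounds} relates the nonnegative rank of this matrix to $\sqrt{I/E}$, where $I$ is the number of bits needed to describe a completion of the function and $E$ is the precision of the entries. The upper and lower bounds differ only by a constant factor, and Section~\ref{complexity} uses this to carry out the reductions. Section~\ref{appl} treats polygons and separating polytopes. \\

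\noindent\textbf{Notation.} Logarithms are in base two. The rows and columns of a matrix $U$ are written $U_{i:}$ and $U_{:j}$, and a matrix without entries has rank and nonnegative rank zero. A \emph{system} consists of finitely many linear equations and inequalities in real variables; its \emph{size} is its number of inequalities. Boolean gates have at most two inputs. An algorithm approximates $\rank_+(M)$ \emph{within a factor $g$} if it returns a number between $\rank_+(M)$ and $g\rank_+(M)$.

\section{Shifted Distance Matrices} \label{sdm}

\subsection{Encoding a Partial Boolean Function}

We number binary strings in the order of the reflected Gray code. Let $\gamma_j=2^j-1$. For $\sigma\in\bits^L$, define
\begin{equation}\label{gray}
a_0=0,\qquad
a_j=\begin{cases} a_{j-1} & \text{if }\sigma_j=0,\\ \gamma_j-a_{j-1} & \text{if }\sigma_j=1,\end{cases}
\qquad \num\sigma=a_L .
\end{equation}
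By induction on $L$, the map $\sigma\mapsto\num\sigma$ is a bijection onto $\{0,\dots,2^L-1\}$. For example, $00,10,11,01$ receive the numbers $0,1,2,3$.

\begin{definition}
A \emph{pair of length $L$} consists of two disjoint sets $A,B\subseteq\bits^L$. A function $h:\bits^L\to\bits$ \emph{separates} it if $h=1$ on $A$ and $h=0$ on $B$. For an integer $E\geq1$, the \emph{shifted distance matrix} $M_E(A,B)$ has rows $\tau\in B$, columns $\sigma\in A$, and entries
\[
(\num\sigma-\num\tau)^2-2^{-E}.
\]
\end{definition}

This matrix is positive and has rank at most three. Multiplying it by $2^E$ turns its entries into integers smaller than $2^{E+2L}$. Hrube\v{s} \cite{H20} related circuit size to the nonnegative rank of the analogous matrix of shifted \emph{Hamming} distances, whose rank grows with $L$. The next subsection is what allows us to work in rank three instead.

\subsection{Geometric Interpretation}

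For integers $a$ and $b$, put
\[
\pi_a=(a,a^2),\qquad D_b(x,y)=y-2bx+b^2,
\]
so that $D_b(\pi_a)=(a-b)^2$. The columns of $M_E(A,B)$ correspond to points of a parabola. Its rows correspond to half-planes $D_b\geq2^{-E}$, each of which cuts off a small neighborhood of another such point. Factorizations come from systems whose projection contains the given points and lies in the given half-planes, by the following standard fact \cite{Y91}.

\begin{lemma}\label{farkas}
Let $\xi_1,\dots,\xi_n$ be solutions of a system of size $s$, and let $g_1,\dots,g_m$ be affine functions that are nonnegative on all its solutions. Then the matrix $(g_i(\xi_j))$ has nonnegative rank at most $s+1$.
\end{lemma}
\begin{proof}
By the Farkas lemma, each $g_i$ agrees on the solution set with a nonnegative combination of the $s$ slacks and the constant $1$.
\end{proof}

The polygon $P_L=\conv\{\pi_0,\dots,\pi_{2^L-1}\}$ has an extension of size $O(L)$, obtained by folding it repeatedly. This technique goes back to Ben-Tal and Nemirovski \cite{BTN}; see \cite{H12,BFMP} for distance matrices and the parabola. We add variables that record on which side of each fold a point lies. Let $\Phi_L(x,y,\alpha)$ be the following system of size $4L$. It has auxiliary variables $x_j,y_j$, the equations $(x_0,y_0)=(0,0)$ and $(x_L,y_L)=(x,y)$, and, for $1\leq j\leq L$,
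\begin{gather*}
y_j-y_{j-1}=\gamma_j(x_j-x_{j-1}),\\
0\leq\alpha_j\leq x_j-x_{j-1},\qquad 0\leq1-\alpha_j\leq\gamma_j-x_j-x_{j-1}.
\end{gather*}

\begin{lemma}\label{fold}
\begin{enumerate}
\item[(a)] For every $\sigma\in\bits^L$, the system $\Phi_L$ has a solution with $(x,y)=\pi_{\num\sigma}$ and $\alpha=\sigma$.
\item[(b)] Every solution satisfies $\|\alpha-\tau\|_1\leq D_{\num\tau}(x,y)$ for all $\tau\in\bits^L$.
\item[(c)] For $L\geq2$, the projection of the solution set on $(x,y)$ is $P_L$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $(x_j,y_j)=(a_j,a_j^2)$, with $a_j$ as in \eqref{gray}. The equations hold because $(a_j-a_{j-1})(\gamma_j-a_j-a_{j-1})=0$. The first factor vanishes if $\sigma_j=0$, and the second if $\sigma_j=1$. In both cases the other factor equals $\gamma_j-2a_{j-1}\geq1$, so the inequalities hold.

(b) Let $b_0,\dots,b_L$ be the sequence \eqref{gray} of $\tau$. Expanding and using the equations gives
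\[
D_{b_j}(x_j,y_j)-D_{b_{j-1}}(x_{j-1},y_{j-1})=(\gamma_j-2b_{j-1})\cdot
\begin{cases} x_j-x_{j-1} & \text{if }\tau_j=0,\\ \gamma_j-x_j-x_{j-1} & \text{if }\tau_j=1.\end{cases}
\]
Since $\gamma_j-2b_{j-1}\geq1$, this is at least $|\alpha_j-\tau_j|$. Now sum over $j$ and use $D_0(0,0)=0$.

(c) The projection contains $P_L$ by (a). Distinct binary strings are at $\ell_1$-distance at least one, so (b) gives $D_b+D_{b+1}\geq1$ for $0\leq b<\gamma_L$. This is the inequality of the edge $[\pi_b,\pi_{b+1}]$. The remaining edge has the inequality $y\leq\gamma_Lx$, which holds because $y=\sum_j\gamma_j(x_j-x_{j-1})$ and $x_j\geq x_{j-1}$.
\end{proof}

\section{Bounds for the Nonnegative Rank} \label{bounds}

\subsection{Upper Bound based on Linear Formulations}

Boolean circuits can be simulated by linear systems \cite{Y91,H20}. We need a version of this simulation that controls the growth of errors, since this determines the admissible shift $2^{-E}$.

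\begin{definition}
An \emph{$(s,d)$-formulation} of $F:\bits^p\to\bits^q$ is a system of size at most $s$, in variables $\alpha\in\R^p$, $\beta\in\R^q$ and possibly others, such that for every $\sigma\in\bits^p$:
\begin{enumerate}
\item[(F1)] some solution has $(\alpha,\beta)=(\sigma,F(\sigma))$;
\item[(F2)] every solution satisfies $\|\beta-F(\sigma)\|_\infty\leq2^d\|\alpha-\sigma\|_\infty$.
\end{enumerate}
\end{definition}

Maps that only copy, delete or reorder bits, or append constants, have $(0,0)$-formulations. Suppose that $F$ has an $(s,d)$-formulation and $G$ an $(s',d')$-formulation. Joining the two systems gives an $(s+s',d+d')$-formulation of $G\circ F$. If $F$ and $G$ have the same input, it gives an $(s+s',\max(d,d'))$-formulation of $\sigma\mapsto(F(\sigma),G(\sigma))$. We use these rules without further mention.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] Every map on $p\geq1$ bits has a $(2^p,\log p)$-formulation.
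\item[(b)] A map computed by a circuit with $s$ gates has a $(4s,s)$-formulation.
\item[(c)] The map that takes $2^e$ words of $q$ bits and an address of $e$ bits, and returns the addressed word, has an $(8\cdot2^eq,2e)$-formulation.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), use variables $u_\rho\geq0$, $\rho\in\bits^p$, with $\sum u_\rho=1$, $\alpha=\sum u_\rho\rho$ and $\beta=\sum u_\rho F(\rho)$. For $\sigma\in\bits^p$ we have $\|\beta-F(\sigma)\|_\infty\leq1-u_\sigma$ and
\begin{equation}\label{simplex}
1-u_\sigma\leq\sum_\rho u_\rho\|\rho-\sigma\|_1=\|\alpha-\sigma\|_1\leq p\|\alpha-\sigma\|_\infty .
\end{equation}
For (b), apply (a) to one gate after another. For (c), halve the list of words $e$ times. Each round evaluates functions of three bits in parallel, and fewer than $2^eq$ such functions are used in total.
\end{proof}

\begin{theorem}\label{upper}
Let $(A,B)$ be a pair of length $L$, separated by a function with an $(s,d)$-formulation. If $E\geq d$, then
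\[
\rank_+(M_E(A,B))\leq s+4L+1 .
\]
\end{theorem}
\begin{proof}
Join $\Phi_L(x,y,\alpha)$, the formulation, and the equation $\beta=1$. For each $\sigma\in A$ there is a solution with $(x,y)=\pi_{\num\sigma}$. For each $\tau\in B$, property (F2) and Lemma~\ref{fold}(b) show that all solutions satisfy
\[
1\leq2^d\|\alpha-\tau\|_\infty\leq2^ED_{\num\tau}(x,y).
\]
Apply Lemma~\ref{farkas} to the functions $D_{\num\tau}-2^{-E}$.
\end{proof}

\subsection{Formulations of Arbitrary Tables}

Hrube\v{s} and Talebanfard \cite{HT} showed that $O(K)$ inequalities suffice to read a $K$-by-$K$ table of bits. We store in each cell a point of the parabola, and recover up to $\mu$ bits from it with a second use of Lemma~\ref{fold}. Packing many bits into one coefficient is known as bit extraction in the theory of neural networks \cite{BMM,VYS}.

\begin{theorem}\label{table}
Let $p,q\geq1$ and $\mu\geq\max(p,q)$ be integers. Every map $F:\bits^p\to\bits^q$ has an $(s,6\mu)$-formulation with
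\[
s=12\sqrt{2^pq/\mu}+18\mu .
\]
\end{theorem}
\begin{proof}
Let $e$ be the largest integer in $[0,p]$ with $2^eq\leq\mu$. Split the input into three strings $(i,j,l)$ of lengths $\lfloor\frac{p-e}2\rfloor$, $\lceil\frac{p-e}2\rceil$ and $e$, and let $K=2^{\lceil(p-e)/2\rceil}$. Either $e=p$ and $K=1$, or $2^{e+1}q>\mu$ and $K^2\leq2^{p-e+1}<4\cdot2^pq/\mu$. Hence
\begin{equation}\label{K}
K\leq2\sqrt{2^pq/\mu}+1 .
\end{equation}
Let $T(i,j)$ be the concatenation of the $2^e$ words $F(i,j,l)$, and let $t_{ij}=\num{T(i,j)}\in[0,2^\mu)$.

We first give a formulation of $T$, with input $\alpha=(\alpha',\alpha'')$ and output $\beta$. Take variables $u_i,v_j\geq0$ with
\[
\sum_iu_i=\sum_jv_j=1,\qquad \alpha'=\sum_iu_i\,i,\qquad \alpha''=\sum_jv_j\,j,
\]
where the strings $i$ and $j$ are read as vectors. For every $i$, impose
\begin{equation}\label{rows}
\Big|x-\sum_jt_{ij}v_j\Big|\leq2^\mu(1-u_i),\qquad
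\Big|y-\sum_jt_{ij}^2v_j\Big|\leq4^\mu(1-u_i).
\end{equation}
Finally, add $\Phi_{2^eq}(x,y,\beta)$. The size of this system is at most $6K+4\mu$.

Fix an input $(i,j)$ and write $t=t_{ij}$. For (F1), take $u_i=v_j=1$ and $(x,y)=\pi_t$. The left-hand sides in \eqref{rows} vanish for the index $i$, and are at most $2^\mu$ and $4^\mu$ for the other indices. Lemma~\ref{fold}(a) completes this to a solution with $\beta=T(i,j)$.

For (F2), consider any solution and let $\eta=\|\alpha-(i,j)\|_\infty$. As in \eqref{simplex}, we have $(1-u_i)+(1-v_j)\leq p\eta$. Therefore \eqref{rows} gives
\[
|x-t|\leq2^\mu(1-u_i)+2^\mu(1-v_j)\leq2^\mu p\eta,
\]
and in the same way $|y-t^2|\leq4^\mu p\eta$. By Lemma~\ref{fold}(b),
\[
\|\beta-T(i,j)\|_1\leq D_t(x,y)=(y-t^2)-2t(x-t)\leq3p\,4^\mu\eta\leq2^{4\mu}\eta .
\]
Thus $T$ has a $(6K+4\mu,4\mu)$-formulation. By Lemma~\ref{basic}(c), selecting the word with address $l$ has an $(8\mu,2\mu)$-formulation. Composing the two and using \eqref{K} proves the theorem.
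\end{proof}

\subsection{Lower Bound based on Counting}

Conversely, a factorization with $k$ terms yields a separating function that can be described with $O(k^2(L+E))$ bits. The proof adapts the rounding argument of Rothvo\ss{} \cite{Rot}, which was applied to polygons in \cite{FRT}. No assumption is made on the ranks of the factors.

\begin{theorem}\label{count}
For all integers $k,L,E\geq1$ there is a family $\mathcal H$ of at most $2^{40k^2(L+E)}$ Boolean functions such that every pair of length $L$ with $\rank_+(M_E(A,B))\leq k$ is separated by a member of $\mathcal H$.
\end{theorem}
\begin{proof}
The nonnegative rank never exceeds $2^L$, so we may assume $k\leq2^L$. The two constant functions take care of the pairs with an empty side. Put $\varepsilon=2^{-E}$ and $\delta=\varepsilon/(3k(k+3))$.

Let $M_E(A,B)=UV$ be a nonnegative factorization of inner dimension $k$. Rescale it so that each nonzero row of $V$ has maximum $1$, and set to zero the columns of $U$ that correspond to zero rows of $V$. All entries of $U$ then lie in $[0,4^L]$.

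Associate with $\tau\in B$ the vector $z_\tau=(1,\num\tau,\num\tau^2,U_{\tau:})\in\R^{k+3}$. Among these vectors, choose a basis of their span with maximum volume. List it as $z_{\tau_1},\dots,z_{\tau_{k+3}}$, with repetitions if needed. By Cramer's rule, every $z_\tau$ is a combination of these with coefficients in $[-1,1]$. For fixed $a\in\R$ and $v\in\R^k$, the residual
\[
R_\tau(a,v)=(a-\num\tau)^2-\varepsilon-U_{\tau:}v
\]
is a linear function of $z_\tau$. Consequently,
\begin{equation}\label{res}
|R_\tau(a,v)|\leq\sum_{i=1}^{k+3}|R_{\tau_i}(a,v)| .
\end{equation}

Round the entries of $U_{\tau_i:}$ down to multiples of $\delta$, and call the resulting row $\tilde u_i$. Define $h(\sigma)=1$ if and only if some $v\in[0,1]^k$ satisfies
\[
\big|(\num\sigma-\num{\tau_i})^2-\varepsilon-\tilde u_iv\big|\leq k\delta\qquad(1\leq i\leq k+3).
\]
For $\sigma\in A$, the vector $v=V_{:\sigma}$ shows that $h(\sigma)=1$. Suppose that $h(\tau)=1$ for some $\tau\in B$, with witness $v$. Then $|R_{\tau_i}(\num\tau,v)|\leq2k\delta$ for all $i$, so \eqref{res} gives $|R_\tau(\num\tau,v)|\leq2\varepsilon/3$. This is impossible, since $R_\tau(\num\tau,v)=-\varepsilon-U_{\tau:}v\leq-\varepsilon$. Hence $h$ separates $(A,B)$.

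The function $h$ depends only on the $k+3\leq4k$ strings $\tau_i$ and rows $\tilde u_i$. Each entry of $\tilde u_i$ takes at most $4^L/\delta+1\leq2^{4L+E+4}$ values. The logarithm of the number of choices is thus at most
\[
4kL+4k^2(4L+E+4)\leq36k^2(L+E),
\]
which leaves room for the two constant functions.
\end{proof}

Call a random pair \emph{$Q$-hard} if each fixed function separates it with probability at most $2^{-Q}$. Given independent copies $(A_j,B_j)$, $j\in\bits^p$, of a random pair of length $\ell$, their \emph{stack} is the pair of length $L=p+\ell$ defined by
\[
A=\bigcup_j\{j\}\times A_j,\qquad B=\bigcup_j\{j\}\times B_j .
\]

\begin{corollary}\label{stack}
Let $(A,B)$ be the stack of $2^p$ copies of a $Q$-hard pair, and suppose that $2^pQ\geq80(L+E)$. With probability at least $1-2^{-2^pQ/2}$,
\[
\rank_+(M_E(A,B))>\sqrt{\frac{2^pQ}{80(L+E)}}\;.
\]
\end{corollary}
\begin{proof}
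By independence, the stack is $2^pQ$-hard. Apply Theorem~\ref{count} with $k$ equal to the integer part of the right-hand side. Then $|\mathcal H|\leq2^{2^pQ/2}$, and a union bound over $\mathcal H$ concludes the proof.
\end{proof}

\section{Computational Complexity} \label{complexity}

Both reductions start from a minimization problem with optimal value $\theta$. They produce a matrix $M$ and a known number $\lambda$ such that $\rank_+(M)$ has order $\lambda\sqrt\theta$.

They use an idea from Hirahara's proof that minimizing programs and circuits for partial functions is NP-hard \cite{Hir}; see also Ilango \cite{Ila}. Each item of the instance receives a random key, and labels are masked with these keys. Reproducing the labels then requires about as much information as the keys of an optimal solution. We stack enough copies for the storage of the keys to dominate all other costs, so that Theorem~\ref{table} and Corollary~\ref{stack} match.

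\subsection{Matrices with Polynomially Bounded Entries}

Fix an integer $\Delta\geq2$, and consider the vertex cover problem for hypergraphs.
\begin{quote}
(VC) Given $N$ vertices and $m\geq1$ edges, each edge being a set of $\Delta$ vertices, find the minimum size $\theta$ of a set of vertices that meets every edge.
\end{quote}
Let $\nu=2\lceil\log N\rceil$, and give each vertex $v$ an independent uniform key $f_v\in\bits^\nu$. A \emph{query} consists of an edge $(v_1,\dots,v_\Delta)$, listed in a fixed order, together with positions $o_1,\dots,o_\Delta\in\{1,\dots,\nu\}$ and bits $c_1,\dots,c_\Delta$. We encode queries as strings of length
\[
\ell=\lceil\log m\rceil+\Delta(\lceil\log\nu\rceil+1).
\]
Let $A(f)$ be the set of queries with $c_i=f_{v_i}(o_i)$ for all $i$. Let $B(f)$ be the set of queries with $c_i\neq f_{v_i}(o_i)$ for all $i$.

\begin{lemma}\label{vchard}
The random pair $(A(f),B(f))$ is $(\theta\nu/2)$-hard.
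\end{lemma}
\begin{proof}
Suppose that one function $h$ separates the pairs of both $f$ and $f'$. If $f_{v_i}\neq f'_{v_i}$ for all vertices of some edge, choose positions $o_i$ where these keys differ and put $c_i=f_{v_i}(o_i)$. This query lies in $A(f)\cap B(f')$, a contradiction. So the vertices where $f$ and $f'$ agree meet every edge, and there are at least $\theta$ of them. For a fixed $f'$, this event has probability at most $\binom N\theta2^{-\theta\nu}\leq2^{-\theta\nu/2}$.
\end{proof}

\begin{theorem}\label{vc}
Fix $\Delta$. From an instance of VC with $N$ sufficiently large, one can construct in randomized polynomial time a positive $n$-by-$n$ integer matrix $M$, of rank at most three and with entries at most $n^{18}$, such that
\begin{equation}\label{sandwich}
\tfrac1{51}\,\lambda\sqrt\theta\;<\;\rank_+(M)\;\leq\;18\,\lambda\sqrt\theta .
\end{equation}
The upper bound always holds, and the lower bound holds with probability at least $1-2^{-N}$. Here $\lambda^2$ is a rational number computable in polynomial time, and $\lambda\to\infty$ as $N\to\infty$.
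\end{theorem}
\begin{proof}
Set
\[
p=4(\ell+\nu),\qquad\mu=2p,\qquad E=7\mu,\qquad\lambda=\sqrt{2^p\nu/\mu}.
\]
Let $(A,B)$ be the stack of $2^p$ copies of the above pair, with keys $f^j$, and let $M=2^EM_E(A,B)$. Note that $L=p+\ell\leq\mu$. We have $2^\ell\leq2m(4\nu)^\Delta$ and $2^\nu\leq4N^2$, so the dimension $n=2^pm\nu^\Delta$ is polynomial. The entries are at most $2^{E+2L}\leq2^{18p}\leq n^{18}$.

\emph{Lower bound.} Since $L+E\leq8\mu$, Lemma~\ref{vchard} and Corollary~\ref{stack} give $\rank_+(M)>\lambda\sqrt{\theta/1280}$, except with probability at most $2^{-2^p\theta\nu/4}\leq2^{-N}$.

\emph{Upper bound.} Let $C$ be an optimal cover, and number its vertices with $\lceil\log\theta\rceil$ bits. The cover is used only in this analysis. On input $(j,w)$, where $w$ is a query, proceed as follows; values on invalid encodings are arbitrary.
\begin{enumerate}
\item From $w$, find the number $\iota$ of the first vertex $v_i$ of its edge that lies in $C$. By Lemma~\ref{basic}(a), this step has a $(2^\ell,\log\ell)$-formulation.
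\item From $(j,\iota)$, find the key $f^j_{v_i}$. This is a table with $p+\lceil\log\theta\rceil\leq\mu$ input bits and $\nu\leq\mu$ output bits. By Theorem~\ref{table}, it has a $(12\lambda\sqrt{2\theta}+18\mu,\,6\mu)$-formulation.
\item From $w$ and this key, return $1$ exactly when $c_i=f^j_{v_i}(o_i)$. This step has a $(2^{\ell+\nu},\log(\ell+\nu))$-formulation.
\end{enumerate}
The resulting function separates $(A,B)$, and the second parameters add up to at most $E$. Theorem~\ref{upper} gives
\[
\rank_+(M)\leq17\lambda\sqrt\theta+2\cdot2^{p/4}+22\mu+1 .
\]
Since $\lambda\geq2^{p/2}/\sqrt{2p}$, the last three terms are $o(\lambda)$.
\end{proof}

\subsection{Reduction from Syndrome Decoding}

Problem VC can be approximated within the factor $\Delta$, so it only yields constant gaps. For larger gaps we use the following problem, which is the binary nearest codeword problem in parity-check form.
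\begin{quote}
(SD) Given $H\in\F_2^{m\times N}$ and a nonzero vector $t$ in its column space, find the minimum number $\theta$ of columns of $H$ that sum to $t$.
\end{quote}
Let $\nu=2\lceil\log(8N)\rceil$, and choose independent uniform keys $f_1,\dots,f_N\in\F_2^\nu$. To draw an \emph{example} for $f$, choose $z_1,\dots,z_N\in\F_2^\nu$ and $\rho\in\F_2^m$ independently and uniformly, and put
\[
c_i=z_i\cdot f_i+\rho\cdot H_{:i}\qquad(1\leq i\leq N).
\]
The example is the string $(z,c)$, of length $\ell=N(\nu+1)$, and its \emph{label} is $\rho\cdot t$. If the columns indexed by $C$ sum to $t$, then
\begin{equation}\label{decode}
\rho\cdot t=\sum_{i\in C}(c_i+z_i\cdot f_i).
\end{equation}
In particular, the label is determined by $f$ and the example. Draw $2N\nu$ independent examples for the same $f$. Put those with label $1$ into $A$ and the others into $B$.

\begin{lemma}\label{sdhard}
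This random pair is $(\theta\nu/4)$-hard.
\end{lemma}
The proof first fixes a maximal set of predictable keys, a device taken from \cite{GLMWZ}. It then applies the usual collision estimate for random parities to the remaining keys.
\begin{proof}
Fix $h$. Let $\mathcal F$ be the set of those $f$ for which $h$ mislabels a random example with probability at most $1/4$. We claim that
\begin{equation}\label{claim}
\Pr[f\in\mathcal F]\leq2^{-\theta\nu/2}.
\end{equation}
This suffices, because $h$ then separates the pair with probability at most
\[
2^{-\theta\nu/2}+(3/4)^{2N\nu}\leq2\cdot2^{-\theta\nu/2}\leq2^{-\theta\nu/4}.
\]

Assume $\mathcal F\neq\emptyset$, and write $f_S=(f_i)_{i\in S}$. Choose an inclusion-maximal set $S\subseteq\{1,\dots,N\}$ such that $f_S$ takes one common value on at least a fraction $2^{-\nu|S|/2}$ of $\mathcal F$; the empty set has this property. Let $\mathcal G$ be the set of all members of $\mathcal F$ with that value of $f_S$. Then
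\[
2^{-\nu|S|/2}|\mathcal F|\leq|\mathcal G|\leq2^{\nu(N-|S|)},
\]
which proves \eqref{claim} if $|S|\geq\theta$. We show that $|S|<\theta$ is impossible.

Let $f$ and $f'$ be independent and uniform in $\mathcal G$. By maximality of $S$, for every nonempty $J$ disjoint from $S$, each value of $f_J$ has probability less than $2^{-\nu|J|/2}\leq(8N)^{-|J|}$. Therefore
\[
\mathbb E_z\Big(\mathbb E_f(-1)^{\sum_{i\in J}z_i\cdot f_i}\Big)^2=\Pr[f_J=f'_J]\leq(8N)^{-|J|}.
\]
For fixed $z$, let $\eta(z)$ be the total variation distance between $(z_i\cdot f_i)_{i\notin S}$ and a uniform vector. The Cauchy--Schwarz inequality and Parseval's identity give
\[
\mathbb E_z\,\eta(z)\leq\frac12\Big(\sum_{J\neq\emptyset}(8N)^{-|J|}\Big)^{1/2}\leq\frac12\big(\exp(1/8)-1\big)^{1/2}<\frac14 .
\]

Now draw $f$ from $\mathcal G$ and then an example for $f$. The function $h$ errs with probability at most $1/4$. If we replace the bits $z_i\cdot f_i$, $i\notin S$, by fresh uniform bits, it therefore errs with probability less than $1/2$. After this replacement, the bits $c_i$ with $i\notin S$ are uniform and independent of $(z,\rho)$. Since $f_S$ is constant, the other $c_i$ depend only on $z$ and on $(\rho\cdot H_{:i})_{i\in S}$. If $|S|<\theta$, then $t$ is not in the span of the columns indexed by $S$. The label $\rho\cdot t$ is then uniform and independent of the modified example, so $h$ errs with probability exactly $1/2$. This is a contradiction.
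\end{proof}

\begin{theorem}\label{sd}
From an instance of SD with $N$ sufficiently large, one can construct in randomized polynomial time a positive integer matrix $M$ of rank at most three, with $O((N\log N)^4)$ rows and columns and entries of $O(N\log N)$ bits, that satisfies \eqref{sandwich} with the same guarantees as in Theorem~\ref{vc}.
\end{theorem}
\begin{proof}
Set
\[
\mu=3\ell,\qquad p=3\lceil\log\mu\rceil,\qquad E=7\mu,\qquad\lambda=\sqrt{2^p\nu/\mu}\geq\mu\sqrt\nu .
\]
Let $(A,B)$ be the stack of $2^p$ copies of the above pair, with keys $f^j$, and let $M=2^EM_E(A,B)$. For large $N$ we have $L=p+\ell\leq\mu$. The dimensions are at most $2^p\cdot2N\nu\leq8\mu^4$, and the entries have at most $9\mu$ bits.

By Lemma~\ref{sdhard} and Corollary~\ref{stack}, we have $\rank_+(M)>\lambda\sqrt{\theta/2560}>\lambda\sqrt\theta/51$, except with probability at most $2^{-2^p\theta\nu/8}\leq2^{-N}$.

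For the upper bound, let $C$ be an optimal solution. The table $j\mapsto(f^j_i)_{i\in C}$ has $\theta\nu\leq\mu$ output bits. By Theorem~\ref{table}, it has a $(12\lambda\sqrt\theta+18\mu,\,6\mu)$-formulation. Given these keys, formula \eqref{decode} computes the label with at most $3\theta\nu\leq\mu$ gates. Lemma~\ref{basic}(b) and Theorem~\ref{upper} now give
\[
\rank_+(M)\leq12\lambda\sqrt\theta+26\mu+1,
\]
and $\mu=o(\lambda)$.
\end{proof}

\subsection{Hardness for Every Fixed Rank}

We use two known results. Each states that, given an instance and a threshold $\theta_0\geq1$, it is NP-hard to distinguish $\theta\leq\theta_0$ from $\theta>\Gamma\theta_0$.
\begin{enumerate}
\item[(H1)] For VC with $\Delta\geq3$, this holds for every constant $1<\Gamma<\Delta-1$, by Dinur, Guruswami, Khot and Regev \cite{DGKR}.
\item[(H2)] For SD, this holds with $\Gamma=N^{1/200}$, by \cite[Chapter 7, Corollary 15]{OAI}; see the account in \cite{Gao}. This recent report is used only for part (b) below.
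\end{enumerate}
By a \emph{randomized reduction} we mean a randomized polynomial-time map that always sends yes-instances to yes-instances, and sends no-instances to no-instances with probability at least $1/2$. Here is our main result.

\begin{theorem}\label{main}
Fix $r\geq3$. Given a nonnegative integer matrix $M$ of rank $r$, with larger dimension $n$, and an integer $k$, it is NP-hard under randomized reductions to distinguish
\[
\rank_+(M)\leq k\qquad\text{from}\qquad\rank_+(M)>gk
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $g\geq1$ is any constant, and the entries of $M$ are at most $n^{18}$;
\item[(b)] $g=n^{1/2000}$, and the entries of $M$ are written in binary.
\end{enumerate}
In particular, unless $\mathrm{NP}=\mathrm{ZPP}$, no polynomial-time algorithm computes the nonnegative rank of rank-$r$ matrices, or approximates it within these factors.
\end{theorem}
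\begin{proof}
Instances of VC or SD with bounded $N$ are solved directly. For the others, take the matrix of Theorem~\ref{vc} or~\ref{sd}, and form its direct sum with an identity matrix so that the rank becomes exactly $r$. This does not decrease the nonnegative rank, and increases it by at most $r=o(\lambda)$. Call the result $M$, and let $k=\lceil19\lambda\sqrt{\theta_0}\,\rceil\leq20\lambda\sqrt{\theta_0}$.

If $\theta\leq\theta_0$, then $\rank_+(M)\leq k$. If $\theta>\Gamma\theta_0$, then with probability at least $1-2^{-N}$,
\[
\rank_+(M)>\frac{\lambda\sqrt{\Gamma\theta_0}}{51}\geq\frac{\sqrt\Gamma}{1020}\,k .
\]
For (a), use (H1) with $\Gamma=(1020g)^2$ and $\Delta>\Gamma+1$. For (b), use (H2): here $\sqrt\Gamma=N^{1/400}$, whereas $n^{1/2000}\leq N^{1/500+o(1)}$.

A polynomial-time algorithm would thus give $\mathrm{NP}\subseteq\mathrm{coRP}$, which implies $\mathrm{NP}=\mathrm{ZPP}$.
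\end{proof}

\section{Applications} \label{appl}

\subsection{Slack Matrices of Polygons}

The matrices above are positive, so they are not slack matrices. However, when $A\cup B=\bits^L$, they can be completed to slack matrices at a small cost.

Let $L,E\geq2$ and $\varepsilon=2^{-E}$. Let $h:\bits^L\to\bits$ take the value $1$ on the two \emph{end strings}, numbered $0$ and $2^L-1$. Put $A=h^{-1}(1)$ and $B=h^{-1}(0)$, and cut off the corners of $P_L$ indexed by $B$:
\[
P(h)=\{(x,y)\in P_L\;|\;D_{\num\tau}(x,y)\geq\varepsilon\text{ for all }\tau\in B\}.
\]

\begin{lemma}\label{cut}
The polygon $P(h)$ has $2^L+|B|$ vertices, and its slack matrix $S_h$ satisfies
\[
\rank_+(M_E(A,B))\leq\rank_+(S_h)\leq\rank_+(M_E(A,B))+12L+3 .
\]
\end{lemma}
\begin{proof}
The function $D_b$ equals $0$ at $\pi_b$, equals $1$ at the neighbors $\pi_{b\pm1}$, and is larger at the other vertices of $P_L$. Each cut therefore replaces $\pi_b$ by the two vertices $\pi_b^\pm=(1-\varepsilon)\pi_b+\varepsilon\pi_{b\pm1}$. Since $\varepsilon<1/2$, different cuts do not meet, and part of every edge of $P_L$ remains. The rows of the cuts and the columns of the uncut vertices form the submatrix $M_E(A,B)$. This gives the first inequality.

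The rest of $S_h$ consists of three blocks. The first is formed by the rows of the edges of $P_L$. The other two, one for each sign, are formed by the rows of the cuts and the columns $\pi_a^\pm$. Their entries are
\[
D_b(\pi_a^\pm)-\varepsilon=(a-b)^2\pm2\varepsilon(a-b).
\]
This is the value at $\pi_a$ of the affine function $D_b(x,y)\pm2\varepsilon(x-b)$, which is nonnegative at all vertices of $P_L$. Each of the three blocks thus consists of values, at points of $P_L$, of affine functions that are nonnegative on $P_L$. By Lemmas~\ref{farkas} and~\ref{fold}(c), each has nonnegative rank at most $4L+1$.
\end{proof}

If one-way functions exist, then so do pseudorandom functions \cite{HILL,GGM}. These are functions $G_\omega:\bits^\kappa\to\bits$, indexed by $\omega\in\bits^\kappa$ and computable in polynomial time from $\omega$ and the input. No randomized polynomial-time algorithm with oracle access can distinguish $G_\omega$, for uniform $\omega$, from a uniformly random function with non-negligible advantage. We use them as Razborov and Rudich did for circuit lower bounds \cite{RR}.

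\begin{theorem}\label{polygon}
Suppose that one-way functions exist, and let $0<\delta<1/2$. No randomized polynomial-time algorithm approximates the extension complexity of every rational $n$-gon within the factor $n^{1/2-\delta}$ with probability at least $2/3$.
\end{theorem}
\begin{proof}
Choose an integer $c\geq1$ such that, for large $\kappa$, each $G_\omega$ has a circuit with at most $\kappa^c$ gates. Put $E=2\kappa^c$ and $L=\lceil(2c/\delta)\log\kappa\rceil$. Given an oracle $G$, let $h(\sigma)=G(\sigma,0,\dots,0)$, except that $h=1$ on the end strings. The polygon $P(h)$ has $n\leq2^{L+1}$ vertices and can be written down in time polynomial in $\kappa$.

If $G=G_\omega$, then $h$ has a circuit with at most $\kappa^c+O(L)\leq E$ gates. Lemma~\ref{basic}(b), Theorem~\ref{upper} and Lemma~\ref{cut} give, for large $\kappa$,
\[
\rank_+(S_h)\leq4E+16L+4\leq5E .
\]

If $G$ is uniformly random, let $k=\lfloor\sqrt{2^L/(160E)}\rfloor$. Since $L\leq E$, the family $\mathcal H$ of Theorem~\ref{count} has at most $2^{2^{L-1}}$ members. The only function that separates $(A,B)$ is $h$, which is uniform among $2^{2^L-2}$ functions. Hence $\rank_+(S_h)>k$ with probability $1-o(1)$.

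Since $E\leq2\cdot2^{\delta L/2}$, the ratio $k/(5E)$ is $\Omega(2^{(1/2-3\delta/4)L})$, which exceeds $n^{1/2-\delta}$ for large $\kappa$. Testing whether the output of the approximation algorithm is at most $k$ would therefore distinguish the two cases with advantage $1/3-o(1)$.
\end{proof}

\begin{remark}
Under the same assumption, no lower bound on $\rank_+$ that is computable in polynomial time is always within $n^{1/2-\delta}$ of the true value, even for polygons. This applies to the rank-three bounds of \cite{GG} and to all their polynomial-time refinements. The exponent $1/2$ is optimal if every $n$-gon has extension complexity $O(\sqrt n)$, which is known for polygons inscribed in a circle \cite{KSZ}.
\end{remark}

\subsection{Polytopes Separating Subsets of the Cube}

The \emph{separation complexity} of $X\subseteq\bits^p$ is the least extension complexity of a polytope $P\subseteq\R^p$ with $P\cap\bits^p=X$. Hrube\v{s} and Talebanfard \cite[Theorem 1]{HT} proved that it is always $O(2^{p/2})$, and that it is at least $2^{\frac p3(1-o(1))}$ for some $X$. Theorem~\ref{table} shows that the smaller exponent is the correct one.

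\begin{corollary}
Every $X\subseteq\bits^p$ has separation complexity $O(2^{p/3})$.
\end{corollary}
\begin{proof}
Let $p\geq10$, so that $\mu=\lceil2^{p/3}\rceil\geq p$. Apply Theorem~\ref{table} to the indicator function of $X$, and add the constraints $\beta=1$ and $\alpha\in[0,1]^p$. This system has size $O(2^{p/3})$, and all its variables are bounded. By (F1) and (F2), a point $\alpha\in\bits^p$ extends to a solution if and only if it lies in $X$.
\end{proof}

\section{Concluding Remarks}

The nonnegative rank becomes hard as soon as it can differ from the rank, that is, at rank three, where the restricted nonnegative rank is still easy to compute. Table~\ref{summary} places this next to the earlier results.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
$r=\rank(M)$ & $\rank_+^*(M)$ & $\rank_+(M)$\\
\hline
$r\leq2$ & equal to $r$ & equal to $r$ \cite{Tho}\\
$r=3$ & polynomial \cite{GG} & NP-hard to approximate$^\dagger$\\
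$r\geq4$ fixed & NP-hard \cite{GG} & NP-hard to approximate$^\dagger$\\
$r$ unbounded & NP-hard \cite{Vav,GG} & NP-hard \cite{Vav}\\
\hline
\end{tabular}
\caption{Complexity as a function of the rank. The entries marked $\dagger$ are given by Theorem~\ref{main} and use randomized reductions.}
\label{summary}
\end{table}

Randomness is needed because our lower bound is a counting argument. Removing it from these reductions would require, in particular, a deterministic polynomial-time construction of rank-three matrices with nonnegative rank $n^{\Omega(1)}$. Moreover, the reductions of Section~\ref{complexity} use partial functions, whereas Lemma~\ref{cut} needs a total one. Two questions therefore remain.

\begin{question}
Does Theorem~\ref{main} hold under deterministic reductions?
\end{question}

\begin{question}
Is it NP-hard to compute the extension complexity of a polygon?
\end{question}

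\end{document}
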